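\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BN}{\mathbb N}
\newcommand{\BR}{\mathbb R}
\newcommand{\SC}{\mathscr C}
\newcommand{\SD}{\mathscr D}
\newcommand{\SE}{\mathscr E}
\newcommand{\SM}{\mathscr M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\mathrm{Re}\,}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Smoothness of Pushforward Measures]{Smoothness of Pushforward Measures:\\ The Aizenbud--Avni Theorem for Higher Rational Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

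\begin{abstract}
We prove that a morphism of smooth complex varieties is flat with $k$-rational fibres if and only if it pushes every smooth compactly supported measure to a measure with $C^{2k}$ density. Morphisms with $k$-Du Bois fibres are characterized in the same way by Sobolev spaces. Both criteria come from an exact formula for the H\"older exponent of pushforward measures, valid for a target of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $F : X \to Y$ be a morphism of smooth varieties over a local field of characteristic zero. This article concerns the following problem: which singularities of the fibres of $F$ correspond to a prescribed smoothness of the measures $F_*\omega$? Here $\omega$ ranges over the \textit{test measures} on $X$, that is, the smooth complex densities of compact support. We shall solve this problem over $\BC$, and obtain the corresponding sufficient conditions over $\BR$.

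\subsection{Continuity and integrability}

Aizenbud and Avni \cite{AA} proved, over non-archimedean fields, that continuity of the densities characterizes flat morphisms whose fibres have rational singularities. Reiser \cite{Rei} proved that such morphisms also give continuous densities over archimedean fields. Glazer, Hendel and Sodin \cite{GHS} studied the range below continuity, and showed that $L^q$-integrability for all finite $q$ characterizes flat morphisms with semi-log-canonical fibres.

When $\dim Y = 1$ one can go further. The critical values are isolated, and the density has an asymptotic expansion at each of them \cite{Bar}. Over $\BC$ the first non-smooth term is governed by the minimal exponent of the fibre. This is due to Loeser \cite{Loe} for isolated singularities and to Davis, L\H{o}rincz and Yang \cite{DLY} in general. When $\dim Y \geq 2$ the critical values form a singular set, and no such expansion is available. As far as we know, no geometric characterization of any degree of smoothness beyond continuity has been given in this case.

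\subsection{Higher smoothness}

Rational and Du Bois singularities are the case $k = 0$ of the $k$-rational and $k$-Du Bois singularities of Hodge theory \cite{FL, JKSY, MOPW}. We shall use these notions only through the numerical criteria recalled in \S \ref{sec: minimal}. Fibres are always scheme-theoretic, and both notions include reducedness.

\begin{thm}\label{thm: main}
Let $F : X \to Y$ be a non-constant morphism of smooth complex varieties and let $k \geq 0$ be an integer.

{\rm (1).} $F$ is flat with $k$-rational fibres if and only if $F_*\omega$ has a density of class $C^{2k}$ for every test measure $\omega$ on $X(\BC)$.

{\rm (2).} $F$ is flat with $k$-Du Bois fibres if and only if $F_*\omega$ has a density in the Sobolev space $W^{2k,q}$ for every test measure $\omega$ on $X(\BC)$ and every $1 \leq q < \infty$.

{\rm (3).} Suppose that $F$ is defined over $\BR$ and is flat with $k$-rational {\rm(}respectively $k$-Du Bois{\rm)} fibres. Then, for every test measure $\omega$ on $X(\BR)$, the density of $F_*\omega$ is of class $C^k$ {\rm(}respectively lies in $W^{k,q}$ for all $1 \leq q < \infty${\rm)}.
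\end{thm}

The question is local, so one may take $Y = \BA^r$. Let $\BF$ be $\BR$ or $\BC$ and put $d = [\BF : \BR]$. For $x \in X(\BF)$, let $\sigma_\BF(F,x)$ be the supremum of those $s \in \BR$ for which $x$ has a neighbourhood all of whose test measures are pushed into the H\"older--Zygmund space $\SC^s(\BF^r)$.

In Definition \ref{defn: alpha} we attach to $F$ and $x$ an algebraic invariant $\alpha(F,x)$. When $F$ is flat at $x$, it is the minimal exponent of the fibre in the sense of Chen, Dirks, Musta\c{t}\u{a} and Olano \cite{CDMO}.

\begin{thm}\label{thm: exponent}
Let $X$ be a smooth variety over $\BF$, let $F : X \to \BA^r$ be a non-constant morphism, and let $x \in X(\BF)$. Then
\[
\sigma_\BF(F,x) \geq d\,\big(\alpha(F,x) - r\big),
\]
and equality holds if $\BF = \BC$.
\end{thm}

The proof is arranged as follows. A Littlewood--Paley piece of $F_*\omega$ at a point $c$ is an oscillatory integral with phase $\la y, F(x) - c \ra$. In \S \ref{sec: oscillatory} we bound an individual oscillatory integral by means of the Bernstein--Sato polynomial, a classical method (compare \cite{Mal, Sai}). The difficulty is uniformity in $c$. This is a stability question of the kind raised by Arnold (see \cite{AGV}) and answered for volumes of sublevel sets by Demailly and Koll\'ar \cite{DK}.

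In \S \ref{sec: upper} we obtain uniformity by a tensor power argument. A high moment in $c$ is a single oscillatory integral in many variables, and its minimal exponent is bounded below by the Thom--Sebastiani theorem of Saito and the restriction theorem of Musta\c{t}\u{a} and Popa. In \S \ref{sec: lower} we prove sharpness over $\BC$, using a Mellin transform and the theorem of \cite{DLY}. These three theorems are quoted in \S \ref{sec: notations} and not reproved. The proofs of Theorems \ref{thm: main} and \ref{thm: exponent} are completed in \S \ref{sec: proofs}.

\subsection{Applications}

Since Theorem \ref{thm: main} is an equivalence, information passes in both directions. In \S \ref{sec: applications} we deduce regularity of the $L^2$ metric on the direct image of the relative canonical bundle, over a base of any dimension. Conversely, we prove by analysis that the convolution of a $k$-Du Bois morphism with an $l$-Du Bois morphism is $(k+l)$-rational. We also show that the nilpotent cone of a simple Lie algebra of rank $r$ and Coxeter number $h$ has minimal exponent $r + 1/h$ at the origin.

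\section{Notations and preliminaries}\label{sec: notations}

\subsection{General notations}

\begin{itemize}
\item[-] $\BN = \{0, 1, 2, \dots\}$ and $e(t) = e^{2\pi i t}$.
\item[-] $\Lambda : \BF \to \BR$ is the trace, and $\la y, c \ra = \sum_{j=1}^r y_j c_j$. The measure $dy$ on $\BF^r$ is self-dual for $e(\Lambda \la y, c \ra)$.
\item[-] $\oint \cdots\, d\zeta$ is the average over the compact group $\{\zeta \in \BF : |\zeta| = 1\}$.
\item[-] Varieties are geometrically irreducible. For real varieties, all invariants of singularities are those of the complexification.
\item[-] $\SD(U)$ is the space of test measures on $U$.
\item[-] The variable $\rho \geq 1$ tends to infinity in all estimates. Implied constants may depend on the test measures but not on $\rho$.
\end{itemize}

\subsection{H\"older--Zygmund spaces}

Let $\mu$ be a compactly supported complex measure on $\BF^r$ and put $\widehat\mu(y) = \int e(\Lambda\la y, c\ra)\, d\mu(c)$. For $\psi \in C_c^\infty(\BF^r \smallsetminus \{0\})$ define
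\[
\Delta_\rho^\psi \mu\,(c) = \int_{\BF^r} \psi(y/\rho)\, \widehat\mu(y)\, e(-\Lambda\la y, c\ra)\, dy .
\]
This is the convolution of $\mu$ with $\rho^{dr} K(\rho\, \cdot)$, where $K$ is a Schwartz function all of whose moments vanish. If $\mu = F_*\omega$, then
\begin{equation}\label{eq: LP}
\Delta_\rho^\psi \mu\,(c) = \rho^{dr} \int_{X(\BF)} \int_{\BF^r} e\big(\Lambda(\rho \la y, F(x) - c \ra)\big)\, \psi(y)\, dy\ \omega(x).
\end{equation}

Fix a radial $\psi_0 \geq 0$ with $\sum_{j \geq 0} \psi_0(y/2^j) = 1$ for $|y| \geq 1$, and write $\Delta_\rho = \Delta_\rho^{\psi_0}$. Then $\mu \in \SC^s$ means that $\|\Delta_\rho \mu\|_\infty = O(\rho^{-s})$. For non-integral $s > 0$ this is the usual H\"older space. We identify a measure with its density. The following facts are standard (see \cite{Tri}); the second is Taylor's formula.

\begin{lem}\label{lem: standard}
Let $l \in \BN$, $1 \leq q < \infty$ and $\epsilon > 0$.

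{\rm (1).} If $\mu \in \SC^s$, then $\|\Delta^\psi_\rho \mu\|_\infty = O(\rho^{-s})$ for every $\psi$. If moreover $s > l$, then $\mu \in C^l$.

{\rm (2).} If $\mu \in C^l$, then $\Delta_\rho^\psi \mu\,(c) = o(\rho^{-l})$ for every $\psi$ and $c$.

{\rm (3).} If $\mu \in W^{l,q}$, then $\mu \in \SC^{l - dr/q}$. If $\|\Delta_\rho\mu\|_q = O(\rho^{-l-\epsilon})$, then $\mu \in W^{l,q}$.

{\rm (4).} If $\mu \geq 0$ and $\mu \in \SC^{-\epsilon}$, then balls of radius $t \leq 1$ have $\mu$-measure $O(t^{dr - \epsilon})$.

{\rm (5).} We have Bernstein's inequality $\|\Delta_\rho\mu\|_\infty \ll \rho^{dr/q} \|\Delta_\rho \mu\|_q$.
\end{lem}

\subsection{Minimal exponents}\label{sec: minimal}

\subsubsection{Functions}

Let $f$ be a nonzero regular function on a smooth complex variety $M$, and let $f(a) = 0$. The local Bernstein--Sato polynomial is the monic polynomial $b(s)$ of least degree for which
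\begin{equation}\label{eq: BS}
P(s) f^{s+1} = b(s) f^s
\end{equation}
near $a$, with $P(s)$ a differential operator depending polynomially on $s$. Its roots are negative rational numbers \cite{Kas}, and $b(s) = (s+1)\widetilde b(s)$ for a polynomial $\widetilde b$.

The \textit{minimal exponent} $\alpha_a(f)$ is the negative of the largest root of $\widetilde b$, with $\alpha_a(f) = \infty$ if $\widetilde b = 1$. As a function of $a \in f^{-1}(0)$ it is lower semicontinuous and takes finitely many values. We need three theorems about it.

\begin{thm}[{\cite[Theorem 0.8]{Sai}}]\label{thm: TS}
For functions $f_1$, $f_2$ as above on $M_1$, $M_2$, the function $f_1 + f_2$ on $M_1 \times M_2$ satisfies $\alpha_{(a_1,a_2)}(f_1 + f_2) = \alpha_{a_1}(f_1) + \alpha_{a_2}(f_2)$.
\end{thm}

\begin{thm}[{\cite[Theorem E]{MP1}}]\label{thm: restriction}
If $M' \subset M$ is a smooth subvariety through $a$ on which $f$ does not vanish identically, then $\alpha_a(f) \geq \alpha_a(f|_{M'})$.
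\end{thm}

\begin{thm}[{\cite{DLY}}]\label{thm: pole}
Suppose that $\alpha_a(f) < \infty$. On every neighbourhood of $a$ in $M(\BC)$, the meromorphic family of distributions $|f|^{2s}/\Gamma(s+1)$ has a pole at $s = -\alpha_a(f)$.
\end{thm}

The last statement is the local form of the theorem that $-\alpha_a(f)$ is the largest nontrivial pole of the archimedean zeta function. The trivial poles are the simple poles at negative integers.

\subsubsection{Morphisms}

\begin{defn}\label{defn: alpha}
Let $F : X \to \BA^r$ be non-constant and let $x \in X(\BC)$. Consider the function $g(x', y) = \la y, F(x') - F(x) \ra$ on $X \times \BA^r$. We define
\[
\alpha(F,x) = \min_{y \in \BC^r \smallsetminus \{0\}} \alpha_{(x,y)}(g).
\]
\end{defn}

Suppose that the fibre $Z$ through $x$ has codimension $r$ at $x$, or equivalently that $F$ is flat at $x$. Then $Z$ is a local complete intersection near $x$. By \cite[Theorem 1.1]{CDMO}, together with semicontinuity and the properness of $\mathbb P^{r-1}$, the number $\alpha(F,x)$ is the local minimal exponent of $Z$ at $x$. The known criteria for higher singularities therefore read as follows.

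\begin{thm}[{\cite{CDM, CDMO, MP2}}]\label{thm: criteria}
Suppose that $F$ is flat at $x$. Then $Z$ is $k$-rational near $x$ if and only if $\alpha(F,x) > r + k$, and $Z$ is $k$-Du Bois near $x$ if and only if $\alpha(F,x) \geq r + k$.
\end{thm}

\section{Oscillatory integrals with homogeneous phase}\label{sec: oscillatory}

All our phases are linear in the variables $y$, which makes the passage from \eqref{eq: BS} to a differential equation particularly simple. Let $f$ be a nonzero regular function on a smooth variety $M$ over $\BF$. For a test measure $\nu$ on $M(\BF)$, $\lambda \in \BF^\times$ and $m \in \BN$, we define
\[
I_\nu(\lambda) = \int_{M(\BF)} e\big(\Lambda(\lambda f)\big)\, \nu, \hskip 15pt I_{\nu,m}(\rho) = \oint \zeta^{-m} I_\nu(\rho\zeta)\, d\zeta .
\]

\begin{lem}\label{lem: decay}
Suppose that $\xi f = f$ for some regular vector field $\xi$. Let $a \in M(\BF)$ with $f(a) = 0$. Then $a$ has a neighbourhood $\Omega \subset M(\BF)$ such that
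\[
I_{\nu,m}(\rho) = O(\rho^{-\gamma})
\]
for all $\nu \in \SD(\Omega)$, $m \in \BN$ and $\gamma < d\,\alpha_a(f)$.
\end{lem}

\begin{proof}
Choose $\Omega$ so that \eqref{eq: BS} holds on it. Write $P(s) = \sum_j P_j\, (s+1)^j$ and put $P = \sum_j P_j\, \xi^j$. Since $\xi f^{s+1} = (s+1) f^{s+1}$, we have $P f^{s+1} = (s+1)\widetilde b(s) f^s$. Specializing $s$ gives $P1 = 0$ and $P f^{j+1} = (j+1)\widetilde b(j) f^j$ for $j \in \BN$. On summing the exponential series we obtain
\[
P\, e(\lambda f) = 2\pi i \lambda\ \widetilde b(\lambda\partial_\lambda)\, e(\lambda f).
\]
If $\BF = \BC$, the remaining factor $e(\overline{\lambda f})$ of $e(\Lambda(\lambda f))$ is antiholomorphic in all variables, so it commutes with $P$ and $\lambda\partial_\lambda$. In both cases, integration by parts yields
\[
\widetilde b(\lambda\partial_\lambda)\, I_\nu(\lambda) = (2\pi i\lambda)^{-1} I_{\nu'}(\lambda), \hskip 15pt \nu' = {}^t\!P \nu \in \SD(\Omega).
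\]

Put $\vartheta = \rho\, d/d\rho$. On the $m$-th angular mode, $\lambda\partial_\lambda$ acts as $\vartheta$ if $\BF = \BR$ and as $\frac12(\vartheta + m)$ if $\BF = \BC$. Hence
\begin{equation}\label{eq: ODE}
\widetilde b\Big(\frac{\vartheta + (d-1)m}{d}\Big) I_{\nu,m}(\rho) = (2\pi i\rho)^{-1} I_{\nu',m+1}(\rho).
\end{equation}
As $m \geq 0$, the operator on the left is a nonzero constant times a product of factors $\vartheta + \kappa$ with $\kappa \geq d\,\alpha_a(f)$. If $(\vartheta + \kappa)u = O(\rho^{-\gamma})$ with $\gamma < \kappa$, then integration of $(\rho^\kappa u)'$ gives $u = O(\rho^{-\gamma})$.

Suppose now that $I_{\nu,m} = O(\rho^{-\gamma_0})$ for all $\nu$ and $m$. Then \eqref{eq: ODE} gives $I_{\nu,m} = O(\rho^{-\gamma})$ for all $\nu$ and $m$, whenever $\gamma \leq \gamma_0 + 1$ and $\gamma < d\,\alpha_a(f)$. The supposition is trivially true for $\gamma_0 = 0$, so the lemma follows after finitely many steps.
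\end{proof}

\section{The uniform estimate}\label{sec: upper}

\begin{prop}\label{prop: upper}
Let $F$ and $x$ be as in Theorem {\rm\ref{thm: exponent}} and let $\beta < \alpha(F,x)$. Then $x$ has a neighbourhood $U \subset X(\BF)$ such that
\[
\|\Delta_\rho F_*\omega\|_\infty = O\big(\rho^{d(r - \beta)}\big) \hskip 10pt \text{for all } \omega \in \SD(U).
\]
\end{prop}

\begin{proof}
We may assume that $F(x) = 0$. Choose $\beta'$ with $\beta < \beta' < \alpha(F,x)$, and an integer $p \geq 1$ with $r/(2p) < \beta' - \beta$. On $M = (X \times \BA^r)^{2p} \times \BA^r$ consider the function
\[
f(x_1, y_1, \dots, x_{2p}, y_{2p}, c) = \sum_{l=1}^{2p} (-1)^l \la y_l, F(x_l) - c \ra .
\]
The Euler vector field $\xi$ of the variables $y_1, \dots, y_{2p}$ satisfies $\xi f = f$.

Let $y \in \BF^r \smallsetminus \{0\}$ and put $a = (x, y, \dots, x, y, 0)$. The restriction of $f$ to $c = 0$ is a sum of $2p$ copies of $\pm g$ in separate variables, with $g$ as in Definition \ref{defn: alpha}. Theorems \ref{thm: restriction} and \ref{thm: TS} give
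\begin{equation}\label{eq: key}
\alpha_a(f) \geq \alpha_a(f|_{c=0}) = 2p\, \alpha_{(x,y)}(g) > 2p\beta'.
\end{equation}

We apply Lemma \ref{lem: decay} at these points and use the compactness of the support of $\psi_0$. This yields open sets $V_1, \dots, V_J$ covering that support, a neighbourhood $U$ of $x$ and a ball $B$ centred at $0 \in \BF^r$ with the following property:
\begin{equation}\label{eq: individual}
I_{\nu,0}(\rho) = O\big(\rho^{-2pd\beta'}\big) \hskip 10pt \text{for all } \nu \in \SD\big((U \times V_j)^{2p} \times B\big), \ \ j = 1, \dots, J.
\end{equation}
Shrink $U$ so that $F(U) \subset \frac14 B$. Choose $\chi \in C_c^\infty(B)$ with $\chi \geq 0$ and $\chi = 1$ on $\frac12 B$. Write $\psi_0 = \sum_{j=1}^J \psi_j$ with $\psi_j \in C_c^\infty(V_j)$.

Now let $\omega \in \SD(U)$ and $\mu = F_*\omega$, and define
\[
S_j(\lambda, c) = \int_U \int_{\BF^r} e\big(\Lambda(\lambda \la y, F(x') - c\ra)\big)\, \psi_j(y)\, dy\ \omega(x').
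\]
On expanding $|S_j|^{2p} = S_j^{\,p}\, \overline{S}{}_j^{\,p}$, we see that $\int \chi(c) |S_j(\lambda,c)|^{2p} dc = I_\nu(\lambda)$, where $\nu$ is a test measure on $(U \times V_j)^{2p} \times B$ that does not depend on $\lambda$. Hence \eqref{eq: individual} gives
\[
\oint \int \chi(c)\, |S_j(\rho\zeta, c)|^{2p}\, dc\, d\zeta = O\big(\rho^{-2pd\beta'}\big).
\]

Since $\psi_0$ is radial, \eqref{eq: LP} shows that $\sum_j S_j(\rho\zeta, c) = \rho^{-dr}\Delta_\rho\mu\,(c)$ for every $\zeta$. By Minkowski's inequality, the $L^{2p}$ norm of $\Delta_\rho\mu$ on $\frac12 B$ is $O(\rho^{d(r-\beta')})$. As $\mu$ is supported in $\frac14 B$, outside $\frac12 B$ we have $\Delta_\rho\mu\,(c) = O(\rho^{dr}(\rho|c|)^{-A})$ for every $A$. Thus $\|\Delta_\rho\mu\|_{2p} = O(\rho^{d(r-\beta')})$. Finally, by Lemma \ref{lem: standard} (5) and the choice of $p$,
\[
\|\Delta_\rho\mu\|_\infty \ll \rho^{dr/(2p) + d(r - \beta')} \leq \rho^{d(r-\beta)}. \qedhere
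\]
\end{proof}

\section{Sharpness over $\BC$}\label{sec: lower}

In this section $\BF = \BC$. On radial functions, the Mellin transform turns the Fourier transform over $\BC$ into multiplication by the gamma factor
\[
G(s) = (2\pi)^{1-2s}\, \frac{\Gamma(s)}{\Gamma(1-s)}
\]
(see \cite[\S 2.2, 5.1]{Qi}). Concretely, we have $\oint e(\Lambda(\zeta z))\, d\zeta = J_0(4\pi|z|)$, and Weber's integral \cite[13.24 (1)]{Wat} reads
\begin{equation}\label{eq: Weber}
4\pi \int_0^\infty J_0(4\pi\rho|z|)\, \rho^{2s-1} d\rho = G(s)\, |z|^{-2s}, \hskip 10pt z \neq 0.
\end{equation}
It converges absolutely for $0 < \Re s < \frac14$. The denominator of $G(s)$ is exactly the gamma function that occurs in Theorem \ref{thm: pole}.

\begin{prop}\label{prop: lower}
Suppose that $\alpha = \alpha(F,x)$ is finite. Let $U$ be an open neighbourhood of $x$, and let $\SE \subset \SD(U)$ span a dense subspace. Then there are $\omega \in \SE$ and $\psi \in C_c^\infty(\BC^r \smallsetminus \{0\})$ such that
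\[
\limsup_{\rho \to \infty}\ \rho^{2(\alpha - r)} \big|\Delta_\rho^\psi F_*\omega\, (F(x))\big| > 0.
\]
\end{prop}

\begin{proof}
Assume that $F(x) = 0$. Some point $(x,y)$ with $y \neq 0$ has $\alpha_{(x,y)}(g) = \alpha$. By Theorem \ref{thm: pole}, the family $G(s)|g|^{-2s}$ of distributions on $U \times (\BC^r \smallsetminus \{0\})$ has a pole at $s = \alpha$. The measures $\omega \otimes \varphi\, dy$, with $\omega \in \SE$ and $\varphi \in C_c^\infty(\BC^r \smallsetminus \{0\})$, span a dense subspace of the test measures on this product. We may therefore choose one of them, say $\nu$, such that the meromorphic function
\[
H(s) = G(s) \int |g|^{-2s}\, \nu
\]
has a pole at $s = \alpha$.

Put $\psi(y) = \oint \varphi(\zeta y)\, d\zeta$, and for $\rho > 0$ let $I(\rho) = \int J_0(4\pi\rho|g|)\, \nu$. By \eqref{eq: LP},
\[
I(\rho) = \rho^{-2r} \Delta_\rho^\psi F_*\omega\,(0).
\]
For small $\Re s > 0$ the function $|g|^{-2s}$ is locally integrable, so \eqref{eq: Weber} and Fubini's theorem give
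\begin{equation}\label{eq: Mellin}
4\pi \int_0^\infty I(\rho)\, \rho^{2s-1} d\rho = H(s).
\end{equation}

Suppose that $I(\rho) = o(\rho^{-2\alpha})$. As $I$ is bounded, the integral in \eqref{eq: Mellin} is then holomorphic for $0 < \Re s < \alpha$, and \eqref{eq: Mellin} holds throughout this strip. Moreover, the integral is $o(1/(\alpha - s))$ as $s$ increases to $\alpha$ along the real axis. This is incompatible with a pole of $H$ at $\alpha$.
\end{proof}

\section{Proofs of Theorems \ref{thm: main} and \ref{thm: exponent}}\label{sec: proofs}

\subsection{Proof of Theorem \ref{thm: exponent}}

The inequality is Proposition \ref{prop: upper}. Over $\BC$, the reverse inequality follows from Proposition \ref{prop: lower} and Lemma \ref{lem: standard} (1). \qed

\subsection{Two auxiliary lemmas}

The first lemma removes the flatness assumption from Theorem \ref{thm: criteria}.

\begin{lem}\label{lem: flat}
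If $\alpha(F,x) \geq r$, then $F$ is flat at $x$. Consequently, $F$ is flat with $k$-rational {\rm(}respectively $k$-Du Bois{\rm)} fibres if and only if $\alpha(F,x) > r + k$ {\rm(}respectively $\alpha(F,x) \geq r + k${\rm)} for all $x \in X(\BC)$.
\end{lem}

\begin{proof}
By Theorem \ref{thm: exponent} over $\BC$, there is a test measure $\omega \geq 0$, positive near $x$, with $F_*\omega \in \SC^{-1}$. Let $Z'$ be a reduced irreducible component of the fibre, passing through $x$, and let $e$ be its codimension. Near a smooth point of $Z'$ close to $x$, the tube of radius $t$ about $Z'$ has $\omega$-measure $\gg t^{2e}$, and $F$ maps it into a ball of radius $O(t)$. Lemma \ref{lem: standard} (4) gives $t^{2e} \ll t^{2r-1}$ as $t \to 0$, so $e \geq r$. Thus the fibre has codimension $r$ at $x$, and $F$ is flat there since $X$ is smooth. The second assertion follows from Theorem \ref{thm: criteria}.
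\end{proof}

The second lemma gains a small power of $\rho$ on passing from $L^\infty$ to $L^q$.

\begin{lem}\label{lem: Lq}
Let $X$ be smooth and affine, let $F : X \to \BA^r$ be dominant, and let $\mu = F_*\omega$ with $\omega \in \SD(X(\BF))$. There is $\delta > 0$ such that, for all $1 \leq q < \infty$ and $A > 0$,
\[
\|\Delta_\rho\mu\|_q \ll \rho^{-\delta/q}\, \|\Delta_\rho\mu\|_\infty + \rho^{-A}.
\]
\end{lem}

\begin{proof}
By generic smoothness, some nonzero polynomial $Q$ over $\BF$ vanishes on all complex critical values of $F$. After replacing $Q$ by a power, $Q \circ F$ annihilates the cokernel of $dF$. Since $X$ is affine, each vector field $Q\, \partial/\partial c_j$ then lifts to a regular vector field on $X$.

Put $R = |Q|^2$, a real polynomial on $\BF^r = \BR^{dr}$. For each real coordinate derivative $\partial$, the vector field $R\partial$ lifts to a smooth vector field on $X(\BF)$. The space $\SM = F_*\SD(X(\BF))$ is stable under multiplication by smooth functions, and integration by parts along the lifts shows that it is stable under $R\partial$. By induction it is stable under $R^{|n|}\partial^n$ for every multi-index $n$. In particular, $R^{|n|}\partial^n\mu$ is a finite measure.

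Let $\eta \in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$, and split $\mu = \mu_1 + \mu_2$ with $\mu_1 = \eta(\rho^{1/2}R)\,\mu$. We have $R \geq \rho^{-1/2}$ on the support of $\mu_2$. By the Leibniz rule, $\partial^n\mu_2$ is a measure of total variation $O(\rho^{|n|/2})$. Since $\psi_0$ vanishes near the origin, it follows that $\|\Delta_\rho\mu_2\|_q = O(\rho^{dr - N/2})$ for every $N$.

Let $E_\rho$ be the $\rho^{-1/2}$-neighbourhood of the support of $\mu_1$. By the rapid decay of the kernel of $\Delta_\rho$, the $L^q$ norm of $\Delta_\rho\mu_1$ outside $E_\rho$ is $O(\rho^{-A})$. The same is thus true of $\Delta_\rho\mu$. Finally, $E_\rho$ lies in a fixed bounded set, and $R = O(\rho^{-1/2})$ on it. As $R$ is a nonzero polynomial, $E_\rho$ has measure $O(\rho^{-\delta})$ for some $\delta > 0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}

By partitions of unity, all the assertions are local on $X$. Composing $F$ with local \'etale coordinates on $Y$ changes neither the germs of the fibres nor the local regularity of the densities. We may thus assume that $X$ is affine and $Y = \BA^r$. We use Lemma \ref{lem: flat} throughout, and treat the sufficiency over $\BR$ and $\BC$ together.

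Suppose that $\alpha(F,x) > r + k$ for all $x$. Then $\sigma_\BF(F,x) > dk$ at every point of $X(\BF)$. By Lemma \ref{lem: standard} (1) and a partition of unity, $F_*\omega \in C^{dk}$. Conversely, let $\BF = \BC$ and suppose that $\alpha(F,x) \leq r + k$ for some $x$. By Lemma \ref{lem: standard} (2), the measure $F_*\omega$ furnished by Proposition \ref{prop: lower} is not in $C^{2k}$.

Suppose next that $\alpha(F,x) \geq r + k$ for all $x$. Then $F$ is flat, hence dominant. Theorem \ref{thm: exponent} and a partition of unity give $F_*\omega \in \SC^{dk - \epsilon}$ for every $\epsilon > 0$. Taking $\epsilon < \delta/q$, we deduce from Lemma \ref{lem: Lq} and Lemma \ref{lem: standard} (3) that $F_*\omega \in W^{dk,q}$. Conversely, let $\BF = \BC$ and suppose that $F_*\omega \in W^{2k,q}$ for all $\omega$ and $q$. Then $\sigma_\BC(F,x) \geq 2k$ by Lemma \ref{lem: standard} (3), and so $\alpha(F,x) \geq r + k$ by Theorem \ref{thm: exponent}. \qed

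\section{Applications}\label{sec: applications}

All varieties in this section are complex, except in the concluding remarks.

\subsection{The $L^2$ metric}

Let $F : X \to Y$ be a proper flat morphism of smooth varieties, of relative dimension $n$. For local holomorphic sections $u$, $v$ of $F_*K_{X/Y}$ and a regular value $c$, put $(u,v)(c) = i^{n^2}\int_{F^{-1}(c)} u \wedge \overline v$.

\begin{cor}
If the fibres of $F$ are $k$-rational, then $(u,v)$ extends across the critical values as a function of class $C^{2k}$. If they are $k$-Du Bois, then $(u,v)$ lies locally in $W^{2k,q}$ for all finite $q$.
\end{cor}

\begin{proof}
In local coordinates on $Y$, the sections $u$ and $v$ correspond to holomorphic top forms $\widetilde u$ and $\widetilde v$ upstairs. Let $\chi$ be a cut-off function on $Y$. Since $F$ is proper, $(\chi \circ F)\, \widetilde u \wedge \overline{\widetilde v}$ is a test measure. Its pushforward has density $\chi\cdot(u,v)$, up to a constant factor, so Theorem \ref{thm: main} applies.
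\end{proof}

\subsection{Convolutions and fibre squares}

The convolution of $F_1 : X_1 \to \BA^r$ and $F_2 : X_2 \to \BA^r$ is the morphism $F_1(x_1) + F_2(x_2)$ on $X_1 \times X_2$. Glazer and Hendel \cite{GH} showed that repeated convolution leads to rational singularities. For higher singularities we have the following.

\begin{cor}\label{cor: convolution}
If $F_1$ and $F_2$ are flat with $k$-Du Bois and $l$-Du Bois fibres respectively, then their convolution is flat with $(k+l)$-rational fibres.
\end{cor}

\begin{proof}
The convolution pushes $\omega_1 \otimes \omega_2$ to $F_{1*}\omega_1 * F_{2*}\omega_2$, which lies in $W^{2k,2} * W^{2l,2} \subset C^{2k+2l}$. Apply Proposition \ref{prop: lower}, with $\SE$ the set of product measures, and Lemma \ref{lem: standard} (2). It follows that $\alpha > r + k + l$ at every point, and Lemma \ref{lem: flat} concludes the proof.
\end{proof}

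\begin{cor}
Let $F : X \to \BA^r$ be non-constant. Then $F_*\omega \in W^{k,2}$ for every test measure $\omega$ if and only if $X \times_{\BA^r} X$ has pure codimension $r$ in $X \times X$ and is $k$-rational.
\end{cor}

\begin{proof}
The fibre square is the zero fibre of $F^-(x_1,x_2) = F(x_1) - F(x_2)$. Since $W^{k,2} * W^{k,2} \subset C^{2k}$, necessity follows as in Corollary \ref{cor: convolution}.

For sufficiency, note that $\sigma_\BC(F^-, \cdot) > 2k$ along the zero fibre. Test measures supported away from this fibre contribute $O(\rho^{-A})$ to $\Delta_\rho F^-_*(\,\cdot\,)(0)$. So for $\mu = F_*\omega$ a partition of unity gives, for some $\epsilon > 0$,
\[
\int \psi_0(y/\rho)\, |\widehat\mu(y)|^2 dy = \Delta_\rho F^-_*(\omega \otimes \overline\omega)\,(0) = O(\rho^{-2k-\epsilon}).
\]
Summing over $\rho = 2^j$ shows that $\mu \in W^{k,2}$.
\end{proof}

\subsection{The nilpotent cone}

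Let $\mathfrak g$ be a simple Lie algebra of rank $r$ and Coxeter number $h$. Let $F : \mathfrak g \to \BA^r$ be given by basic invariants of degrees $d_1 \leq \dots \leq d_r = h$. By \cite{Kos}, $F$ is flat and its zero fibre is the nilpotent cone.

\begin{prop}
The minimal exponent of the nilpotent cone at the origin is $r + 1/h$.
\end{prop}

\begin{proof}
By Theorem \ref{thm: exponent}, we must show that $\sigma_\BC(F,0) = 2/h$. Let $\mathfrak h \oplus \mathfrak n$ be a Borel subalgebra, $K$ a compatible maximal compact subgroup of the adjoint group, $W$ the Weyl group, and $\pi = F|_{\mathfrak h}$.

In the coordinates $\mathrm{Ad}(\kappa)(z + n)$, Lebesgue measure on $\mathfrak g$ is a constant times $|\Pi(z)|^2 d\kappa\, dz\, dn$, where $\Pi$ is the product of the positive roots. The real Jacobian of $\pi$ is also a constant times $|\Pi|^2$. Hence a test measure with density $\varphi$ is pushed to the density $v$ given by $v \circ \pi = u$, where, up to a constant factor,
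\[
u(z) = \sum_{w \in W} \int_K \int_{\mathfrak n} \varphi\big(\mathrm{Ad}(\kappa)(wz + n)\big)\, dn\, d\kappa .
\]
This is a smooth $W$-invariant function on $\mathfrak h$.

\vskip 3pt
\textsc{Claim.} Let $W$ be any Weyl group, acting on a complex vector space $\mathfrak h$ with all degrees at most $h$, and let $\pi$ be the quotient map. If $u$ ranges over a bounded subset of $C^\infty(\mathfrak h)^W$, then the functions $v$ with $v \circ \pi = u$ are locally H\"older of exponent $2/h$, uniformly in $u$.

\vskip 3pt
\textsc{Proof of Claim.} We use induction on $|W|$, the trivial group being clear since $h \geq 2$. The variables in $\mathfrak h^W$ enter as smooth parameters, so we may assume that $\mathfrak h^W = 0$. Near a nonzero point, $\pi$ is the quotient map of the stabilizer followed by a local biholomorphism. The stabilizer is a proper parabolic subgroup, and its degrees are at most $h$. So the claim holds away from the origin.

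Invariance gives $du(0) = 0$. Therefore the functions $u_t(z) = t^{-2}(u(tz) - u(0))$, $0 < t \leq 1$, form a bounded family. Let $v_t$ correspond to $u_t$. Put $|c|_* = \max_j |c_j|^{1/d_j}$ and $t \cdot c = (t^{d_j}c_j)_j$. Given $c$, $c'$ with $1 \geq t = |c|_* \geq |c'|_*$ and $t > 0$, write $c = t \cdot a$ and $c' = t \cdot a'$. Since $|a|_* = 1$, we have $|v_t(a) - v_t(a')| \ll |a - a'|^{2/h}$: this follows from the previous paragraph when $a'$ is near $a$, and from boundedness otherwise. Hence
\[
|v(c) - v(c')| = t^2\, |v_t(a) - v_t(a')| \ll t^2 \big(t^{-h}|c - c'|\big)^{2/h} = |c - c'|^{2/h}.
\]

\vskip 3pt
The claim gives $\sigma_\BC(F,0) \geq 2/h$. For the reverse inequality take $\varphi = \chi(|\cdot|^2)$, where the norm is $K$-invariant and $\chi$ is a nonzero nonincreasing smooth function on $[0,\infty)$ with arbitrarily small support. Then $u(z) = u(0) - C|z|^2 + O(|z|^4)$ with $C > 0$. On the $c_r$-axis, $|z|^2$ is a positive constant times $|c_r|^{2/h}$. So $v \notin \SC^s$ for any $s > 2/h$.
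\end{proof}

\subsection{Concluding remarks}

\begin{example}
Equality in Theorem {\rm\ref{thm: exponent}} can fail over $\BR$, and so can the converse of Theorem {\rm\ref{thm: main} (3)}. The function $F = (x_1^2 + \dots + x_n^2)^2$ has a non-reduced zero fibre. Yet on $\BR^n$ its pushforward densities are smooth away from $0$ and are $O(|c|^{n/4 - 1})$, hence continuous when $n \geq 5$.
\end{example}

\begin{rem}
We make no assertion over non-archimedean fields, where Lemma {\rm\ref{lem: decay}} would require a different proof. The moment argument of {\rm\S \ref{sec: upper}} also gives no information on the powers of $\log\rho$ that may occur at the critical exponent.
\end{rem}

\end{document}
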